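\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Mirror symmetry in integral and colored HOMFLYPT homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\B{\mathbf B}
\def\L{\mathcal L}
\def\O{\mathcal O}
\def\A{\mathcal A}
\def\lra{\longrightarrow}
\def\Hom{\mathrm{Hom}}
\def\HH{\mathrm{HH}}
\def\Cone{\mathrm{Cone}}

\begin{document}
\maketitle

\begin{abstract}
We show that the totally reduced triply-graded homology of a link, with integer
coefficients, is a representation of the group scheme $SL_2.$ Hence the symmetry
predicted by Dunfield, Gukov and Rasmussen holds over $\Z$ and in every
characteristic. We extend the symmetry to links colored by arbitrary Young
tableaux, where it transposes the colors. For every knot it identifies the
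homology colored by a symmetric power with the homology colored by an exterior
power, as conjectured by Gukov and Sto\v{s}i\'c.
\end{abstract}

\section{Link homology over the integers and with colors}

Khovanov and Rozansky [KR] lifted the HOMFLYPT polynomial to a triply-graded
homology theory, and pointed out that their construction makes sense over $\Z.$
The polynomial has a symmetry which inverts the variable $q.$ On colored
polynomials this symmetry also transposes the Young diagrams. Neither fact is
visible in the complexes. Dunfield, Gukov and Rasmussen [DGR] conjectured that
the first symmetry lifts to homology. Gukov and Sto\v{s}i\'c [GS] conjectured
the same for the second, which they called mirror symmetry. To our knowledge,
the first conjecture has been proved only in characteristic zero, and the second
only for special knots. We prove the first over $\Z$ and the second for all
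knots.

We use the description of the theory by bimodules [Kh], [Kr]. Grade
$R=\Z[x_1,\dots,x_n]$ by \emph{weight}, each $x_l$ having weight $1,$ and let
$\{1\}$ raise weights by one. The left and right actions of $R$ on a bimodule
are written $x_l$ and $x_l'.$ They belong to the top and the bottom of a braid,
which we orient downward. Let $B_l=R\otimes_{R^{s_l}}R,$ where $s_l$ exchanges
$x_l$ and $x_{l+1}.$ Let $b:B_l\to R$ be the multiplication, and define
$b^*:R\to B_l$ by $b^*(1)=x_l-x'_{l+1}.$ To a positive and a negative crossing
assign the complexes
$$ C_+=\big(B_l\stackrel{b}{\lra}R\big),\hspace{0.4in}
   C_-=\big(R\{1\}\stackrel{b^*}{\lra}B_l\big), $$
placed in homological degrees $-1$ and $0.$ By \emph{bidegree} we mean the pair
(weight, homological degree).

Let $D$ be a braid diagram with $n$ strands and $m$ crossings whose closure has
$c$ components. Let $M(D)$ be the tensor product of the complexes of its
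crossings. Apply Hochschild cohomology to each term, and raise the weight on
$\HH^h$ by $h+(n-c-m)/2.$ The homology of the resulting complex is
$$H(D)=\bigoplus H^{i,j,h}(D),$$
where $i$ is the weight and $j$ the homological degree. It is a link invariant
up to a shift of $j$ and $h.$ After regrading, it is the homology of [KR]
tensored with an exterior algebra on one generator. Put $\delta=i+j.$ The
\emph{mirror} $H^\dagger$ of a triply-graded group $H$ is given by
$$ (H^\dagger)^{i,j,h}=H^{-i,\,j+2i,\,h}.$$
Thus the mirror reverses the weight and keeps $\delta$ and $h.$

Each edge of $D$ carries a variable. Choose a base point on each component
$\gamma,$ and let $x_\gamma$ be the variable there. The \emph{totally reduced}
homology $\widehat H(D)$ is the homology of $\HH(M(D))$ tensored with the Koszul
complex of the $x_\gamma.$ It is finitely generated. For a knot it is the reduced
homology $\overline H(D)$ tensored with an exterior algebra on one generator of
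degree $(0,0,1).$

We also need the deformation of Gorsky and Hogancamp [GH]. Each complex $C_\pm$
has an endomorphism $\xi$ of bidegree $(1,-1),$ equal to $b^*$ for $C_+$ and to
$b$ for $C_-.$ It satisfies
\begin{equation}\label{xi}
\xi^2=0,\hspace{0.3in}[d,\xi]=x_l-x'_{l+1},\hspace{0.3in}(x_l-x'_l)\xi=0.
\end{equation}
The link makes two \emph{passages} $p$ through each crossing. Put $\xi_p=\xi$
for the passage from $x_l$ to $x'_{l+1},$ and $\xi_p=-\xi$ for the other one.
Let $\xi_\gamma$ be the sum of the $\xi_p$ along $\gamma.$ Take variables
$y_\gamma$ of bidegree $(-1,2),$ and define
$$ CY(D)=\HH(M(D))\otimes\Z[y_\gamma],\hspace{0.3in}
   d_y=d+\sum_\gamma y_\gamma\xi_\gamma .$$
The homology of this complex is denoted $HY(D).$

\begin{theorem}\label{thm-one}
For any braid diagram $D,$ the groups $HY(D)$ and $\widehat H(D)$ are
representations of the group scheme $SL_2$ over $\Z.$ The action preserves
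$\delta$ and $h,$ and its weight grading is $i.$ On $HY(D)$ it is compatible with
the standard action on each pair $(x_\gamma,y_\gamma).$ In particular,
$$\widehat H(D)\cong\widehat H(D)^\dagger\ \ \mbox{for links},\hspace{0.3in}
  \overline H(D)\cong\overline H(D)^\dagger\ \ \mbox{for knots},$$
torsion included. The same holds with coefficients in any field.
\end{theorem}

Next we introduce colors. Let $M_k$ be the complex of the positive full twist on
$k$ strands, and put $N_k=k(k-1)/2.$ Let $U_k$ be the part of the complex $CY$ of
this braid with $h=0,$ so that $U_k=\Hom(R,M_k)\otimes\Z[y_1,\dots,y_k].$

\begin{prop}\label{prop-ideal}
The link splitting map of [GH] identifies the homology of $U_k$ with an ideal
$J_k\subset\Z[x_1,\dots,x_k,y_1,\dots,y_k].$ This ideal contains all alternating
polynomials, and $SL_2$ acts on it by linear substitutions.
\end{prop}

For a Young diagram $\mu$ with $k$ boxes let
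$$\Delta_\mu=\det\big(x_l^{a}y_l^{a'}\big).$$
Here $1\le l\le k,$ and $(a,a')$ runs over the boxes of $\mu,$ with the row $a$
and the column $a'$ counted from zero. Represent $\Delta_\mu$ by a cycle of $U_k$
and set $y=0.$ We get a chain map
$$\alpha_\mu:R\lra M_k,$$
well defined up to homotopy and sign. If $\Delta_\mu$ has degree $d_1$ in $x$ and
$d_2$ in $y,$ then $\alpha_\mu$ has bidegree
\begin{equation}\label{degalpha}
(N_k+d_1-d_2,\ 2d_2-2N_k).
\end{equation}
In $\Cone(\alpha_\mu)$ we shift $R$ to account for this bidegree.

Let $T$ be a standard tableau with $r$ boxes, and let $T_k$ be the diagram formed
by its first $k$ boxes. Following Elias and Hogancamp [EH], put
$$ K_T=\bigotimes_{k=2}^r\ \bigotimes_{\mu}\ \Cone(\alpha_\mu).$$
Here $\mu$ runs over the diagrams, other than $T_k,$ that are obtained by adding
a box to $T_{k-1},$ and $\alpha_\mu$ acts on the last $k$ of the $r$ strands. In
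the Hecke algebra, the class of $\Cone(\alpha_\mu)$ is the full twist minus its
eigenvalue $q^{N_k+d_1-d_2}$ on the representation $\mu.$ The boxes that can be
added to a diagram have distinct contents. So the class of $K_T$ is a nonzero
multiple of the Young idempotent of $T.$

Now color each component of $D$ by a standard tableau, and write $\mathbf T$ for
the coloring. Replace a component whose tableau $T$ has $r$ boxes by $r$ parallel
strands, and insert $K_T$ at its base point. Apply $\HH,$ and tensor with the
Koszul complex of the variables at the top of the inserted complexes. Normalize
the weight as for the cabled diagram with all the full twists inserted. Denote
the homology by $\widehat H(D,\mathbf T).$ Its Euler characteristic is the colored
HOMFLYPT polynomial times a nonzero factor that depends only on the colors and
the normalization. Let $\mathbf T'$ be the coloring by the transposed tableaux.

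\begin{theorem}\label{thm-two}
For any braid diagram $D$ and any coloring $\mathbf T$ there is an isomorphism of
triply-graded abelian groups
$\widehat H(D,\mathbf T')\cong\widehat H(D,\mathbf T)^\dagger.$
\end{theorem}

For one row and for one column there are older theories, built in quite
different ways. Let $D$ be a knot diagram, let $D^r$ be its $r$-cable, and work
over $\Q.$

The symmetric power $S^r$ is represented by Hogancamp's finite projector $K_r,$
see [Ho], [HM]. Let $H(D,S^r)$ be the homology of $\HH(K_r\otimes M(D^r)).$

The exterior power $\Lambda^r$ is represented by the bimodule
$B^{(r)}=R\otimes_{R^{S_r}}R.$ Let $H(D,\Lambda^r)$ be the homology of
$\HH(B^{(r)}\otimes M(D^r))$ tensored with the Koszul complex of
$x_1,\dots,x_r.$ This is the cabled form of the theory of [MSV], [WW], reduced as
in [We].

In both theories the polynomial generators of the unknot have been removed and
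its exterior generators have been kept. Both are finite-dimensional.

\begin{theorem}\label{thm-three}
For every knot diagram $D$ and every $r\ge1,$
$$H(D,S^r)\cong H(D,\Lambda^r)^\dagger,$$
up to an overall shift in the grading.
\end{theorem}

In characteristic zero, the symmetry of Theorem~\ref{thm-one} was proved by
Oblomkov and Rozansky [OR] and by Gorsky, Hogancamp and Mellit [GHM]. Galashin and
Lam [GL] obtained it for one Hochschild degree of Richardson knots. Our starting
point is [GHM]. There a raising operator $e$ is constructed on $HY(D),$ and the
hard Lefschetz property is proved for it by a skein induction. Our operator is an
integral form of theirs, our algebra $\A$ is an integral form of a part of their
algebra, and we use a similar induction.

Hard Lefschetz is false over $\Z,$ since $e^2$ is divisible by $2.$ We replace it
by a different property. The divided powers of $e$ turn a complex into a family
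of complexes over $\P^1,$ and we show that the homology of the family is constant.
The idea of recognizing representations of a group among those of a Borel
subgroup in this way is classical [CPSK]. A map between two such families can
specialize to $\alpha_\mu$ at $0$ and to $\alpha_{\mu'}$ at $\infty.$ Its cone
again has constant homology, and this gives the colored symmetry.

The colored conjecture appears in [GS] and in refined form in [GGS]. Conners [Co]
verified it for positive torus knots colored by a row or a column, by computing
both sides. See [Xu] for recent computations with two-strand torus knots.

We end this section with the limits of these results.

\begin{itemize}
\item The theorems hold diagram by diagram, and their proofs do not use the
invariance of colored homology. Over $\Q,$ invariance of $\widehat H(D,\mathbf T)$
for framed links comes from the naturality of cabled crossings [LMRSW].
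\item We compare $K_T$ with older constructions only for a row and for a column,
and only over $\Q.$ We do not treat the infinite projectors of [EH], or the
fourth grading predicted in [GGS].
\item We do not check that the action in Theorem~\ref{thm-one} is preserved by
Markov stabilization. The symmetry of the groups does not depend on this.
\item In characteristic zero the action is expected to extend to the Lie algebra
of Hamiltonian vector fields on the plane [GHM]. Our method does not give this
extension.
\end{itemize}

\section{Proofs}

{\bf 1. Representations of the Borel subgroup.}

\vspace{0.1in}

Let $G=SL_2$ over $\Z,$ and let $\B$ be its upper triangular subgroup. A
$\B$-module is an abelian group, graded by weight, with a system of divided
powers $e^{(m)}.$ The operator $e^{(m)}$ raises the weight by $2m,$ and each
element is killed by almost all of them. We write $\exp(se)=\sum s^me^{(m)}.$ The
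standard representation has basis $x,y$ with $ey=x.$

Call a $\B$-module \emph{integrable} if it is the restriction of a $G$-module.
Our complexes of $\B$-modules are graded by $\delta.$ Call such a complex
integrable if its homology is. Signs are always governed by the parity of $j,$
which $\B$ preserves.

A $\B$-module $V$ defines a $G$-equivariant quasi-coherent sheaf $\L(V)$ on
$\P^1=G/\B.$ The functor $\L$ is exact and respects tensor products. The points
$0$ and $\infty$ are fixed by the diagonal torus. The fiber of $\L(V)$ at $0$ is
$V,$ and the fiber at $\infty$ is $V$ with its weights reversed. Call a sheaf
\emph{constant} if it has the form $A\otimes\O$ for an abelian group $A.$

\begin{lemma}\label{borel}
Constant sheaves are closed under kernels, cokernels and extensions. A
$\B$-module $V$ is integrable iff $\L(V)$ is constant. Any $\B$-map between
integrable modules is a $G$-map.
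\end{lemma}

\emph{Proof:} The functor $A\mapsto A\otimes\O$ is exact. Moreover,
$H^0(A\otimes\O)=A$ and $H^1(A\otimes\O)=0.$ So this functor is fully faithful,
and its image is closed under kernels and cokernels. A sheaf $\mathcal E$ is
constant iff $H^0(\mathcal E)\otimes\O\to\mathcal E$ is an isomorphism. By the
five lemma this property passes to extensions.

If $V$ is a $G$-module, then $\L(V)=V\otimes\O.$ Conversely, if $\L(V)$ is
constant, restriction to $0$ identifies the $G$-module $H^0(\L(V))$ with $V.$
This identification is natural in $V.$ $\square$

\vspace{0.1in}

Hence, if two of the three complexes in an exact triangle are integrable, so is
the third. Here is a consequence that we will use several times. Let $C$ be an
integrable complex on which $x$ and $y$ act compatibly with the standard
representation. Then the Koszul complex of $x,y$ on $C$ is integrable. Indeed, it
is filtered by the tensor products of $C$ with the exterior powers of that
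representation.

\vspace{0.1in}

{\bf 2. Rigged complexes and the raising operator.}

\vspace{0.1in}

A \emph{box} is a set of adjacent strands together with a permutation, which
joins the top ends to the bottom ends by passages $p.$ A passage starts at a
variable $x_p^{in}$ and ends at a variable $x_p^{out}.$ Put
$\rho_p=x_p^{in}-x_p^{out}.$

Let $M$ be a bounded complex whose terms are direct summands of finite sums of
shifted tensor products of the $B_l.$ The empty product $R$ is allowed. A
\emph{rigging} of $M$ consists of bimodule endomorphisms $\xi_p$ of $M,$ of
bidegree $(1,-1),$ and a bimodule endomorphism $u$ of $M\otimes\Q,$ of bidegree
$(2,-2).$ The $\xi_p$ anticommute, square to zero, and commute with $u.$ We
require
$$ \sum_p\xi_p=0,\hspace{0.25in}[d,\xi_p]=\rho_p,\hspace{0.25in}
   [d,u]=\frac12\sum_p(x_p^{in}+x_p^{out})\xi_p .$$
We also require that $M$ be preserved by the divided powers of
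$$ \hat u=u+\frac12\sum_{p<p'}\xi_p\xi_{p'}. $$
This last condition does not depend on the order of the passages. Changing the
order changes $\hat u$ by an integral combination of the $\xi_p\xi_{p'},$ and
such a combination has integral divided powers.

The complexes $C_\pm$ are rigged with $u=0.$ Indeed,
$\frac12\sum(x_p^{in}+x_p^{out})\xi_p=(x_l-x'_l)\xi,$ which is zero by
(\ref{xi}).

Now stack several rigged boxes, and let $M$ be the tensor product of their
complexes. Order all their passages in any way, and put
\begin{equation}\label{uhat}
\hat u=\sum_{\mathrm{boxes}}u+\frac12\sum_{p<p'}\xi_p\xi_{p'}.
\end{equation}
For two distinct boxes, the sum of all $\xi_p\xi_{p'}$ with $p$ in the first and
$p'$ in the second is zero. So the cross terms in (\ref{uhat}), which are half of
the same sum with some signs changed, are integral. Therefore $\hat u$ has
integral divided powers. Since $\sum\rho_p=0,$ we get
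\begin{equation}\label{du}
[d,\hat u]=\sum_p\Big(x_p^{in}+\sum_{p'<p}\rho_{p'}\Big)\xi_p .
\end{equation}
If we list the passages strand by strand, from top to bottom, the inner sum
telescopes. This shows that the stack is itself a rigged box, in which the
operator $\xi$ of a strand is the sum of the $\xi_p$ along it. In particular,
every $M(D)$ is rigged.

Close up the stack, and define $CY$ as in Section 1. Order the components, and
list the passages of each component starting from its base point. The top and
bottom variables agree on $\HH(M),$ so there (\ref{du}) reads
$[d,\hat u]=\sum x_\gamma\xi_\gamma.$ Put
$$ e=\sum_\gamma x_\gamma\frac{\partial}{\partial y_\gamma}+\hat u. $$
More precisely, define $\exp(se)$ as $\exp(s\hat u)$ followed by the substitution
$y_\gamma\mapsto y_\gamma+sx_\gamma.$ Conjugation by the first operator subtracts
$s\sum x_\gamma\xi_\gamma$ from $d_y,$ and conjugation by the second adds it back.
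So $CY$ is a complex of $\B$-modules. The action is compatible with
multiplication by $x_\gamma$ and $y_\gamma.$

A map between two rigged complexes in the same box, commuting with $d,$ $\xi_p$
and $u,$ induces a $\B$-map of the complexes $CY.$ Call the map an
\emph{equivalence} if it is a homotopy equivalence of complexes of bimodules. An
equivalence induces a quasi-isomorphism on $CY.$ To see this, filter by the degree
in $y.$ The filtration is finite in each homological degree.

\begin{lemma}\label{basepoints}
The action of $\B$ on $HY$ does not depend on the base points or on the order of
the components. It is preserved by cyclic permutations of the boxes.
\end{lemma}

\emph{Proof:} Write $\partial=\partial/\partial y_\gamma.$ Moving the base point of
$\gamma$ across a passage $p$ adds $-\rho_p\partial-\xi_p\xi_\gamma$ to $e.$ So it
multiplies $\exp(se)$ by
$$\exp(-s\rho_p\partial)(1-s\xi_p\xi_\gamma)
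 =1+\Big[d_y,\ \sum_{m\ge1}(-s)^m\rho_p^{m-1}\xi_p\frac{\partial^m}{m!}\Big].$$
The homotopy on the right is defined over $\Z.$

Exchanging two consecutive components multiplies $\exp(se)$ by
$1\pm s\xi_\gamma\xi_{\gamma'}.$ This is homotopic to $1,$ because
$\xi_\gamma\xi_{\gamma'}=[d_y,\xi_\gamma\,\partial/\partial y_{\gamma'}].$

Finally, the isomorphism $\HH(M\otimes M')\cong\HH(M'\otimes M)$ is natural in $M$
and $M'.$ Hence it commutes with all our operators. $\square$

\vspace{0.1in}

{\bf 3. Braid relations.}

\begin{lemma}\label{braidrel}
Suppose that $D$ and $D'$ represent the same braid. Shift $M'=M(D')$ so that it is
homotopy equivalent to $M=M(D).$ Then there are a rigged complex $M''$ and
equivalences $M\leftarrow M''\to M'.$
\end{lemma}

\emph{Proof:} The ring $R^e=R\otimes_{R^{S_n}}R$ acts on all our bimodules. Let
$\A$ be the dg algebra over $R^e$ generated by odd elements $\xi_p$ with
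$\sum\xi_p=0$ and by the divided powers of an even element $\hat u.$ Its
differential is given by $d\xi_p=\rho_p$ and by (\ref{du}). It squares to zero
because
$$2d^2\hat u=\sum_p\big((x_p^{in})^2-(x_p^{out})^2\big)+\Big(\sum_p\rho_p\Big)^2=0$$
and $R^e$ has no torsion. A rigging is the same as a dg $\A$-module structure.

The algebra $\A$ is free over $R^e,$ of finite rank in each homological degree.
The quotient $\overline\A=\A/R^e$ lies in degrees $\le-1.$ Consider the bar
resolution
$$\widetilde M=\bigoplus_{t\ge0}\A\otimes\overline\A[1]^{\otimes t}\otimes M,$$
with tensor products taken over $R^e.$ Its augmentation to $M$ is a homotopy
equivalence of complexes of bimodules.

We extend a homotopy equivalence $M\to M'$ to an $\A$-map $\widetilde M\to M'$ by
induction on $t.$ The obstruction at step $t\ge1$ lies in
$$H^1\,\Hom_{R^e}\big(\overline\A[1]^{\otimes t},\,\Hom(M,M')\big).$$
The complex $M$ is invertible, so $\Hom(M,M')$ has cohomology $R$ in degree $0$
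only. The complex $\overline\A[1]^{\otimes t}$ is free and lies in degrees
$\le-2t.$ So the obstruction group vanishes. The resulting map is again a homotopy
equivalence of complexes of bimodules.

It remains to make $\widetilde M$ bounded. It is split exact in very negative
degrees. For $a\ll0,$ take all its terms of degree less than $a,$ together with
the image of $d$ in degree $a.$ They form a contractible subcomplex, which is a
direct summand in each degree. It is an $\A$-submodule, since $\A$ lies in
degrees $\le0.$ It maps to zero in $M$ and in $M'.$ Let $M''$ be the quotient.
$\square$

\vspace{0.1in}

The shift in the lemma comes from
$C_+\otimes C_-\simeq R\{1\}[1].$ Its effect on weights is cancelled by the term
$-m/2$ in our normalization. Thus $HY(D)$ and $HY(D')$ are isomorphic
$\B$-modules, up to a shift of $\delta.$

\vspace{0.1in}

{\bf 4. The skein triangle.}

\vspace{0.1in}

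Put $\tilde x=x_l-x_{l+1},$ and let $C_*$ be the complex
$R\{1\}\stackrel{\tilde x}{\lra}R.$ Write it as $R\otimes\Lambda(\theta),$ with
differential $\tilde x\,\partial_\theta.$ Multiplication by $\theta$ satisfies the
relations (\ref{xi}). So $C_*$ is rigged in the same box as a crossing, with
$\xi=\theta$ and $u=0.$ The maps
$$ f=(1,b):C_-\lra C_*,\hspace{0.3in} g=(b^*,1):C_*\lra C_+ $$
commute with $d$ and $\xi.$ Their composition is $[d,\eta],$ where $\eta$ is the
identity map from the term $B_l$ of $C_-$ to the term $B_l$ of $C_+.$ For degree
reasons $[\xi,\eta]=0.$ So $(\eta,g):\Cone(f)\to C_+$ is a map of rigged
complexes. Cancelling its three identity components shows that it is an
equivalence.

Let $D_+,D_-,D_*$ be diagrams that differ only by having $C_+,C_-,C_*$ at one
place. We give all three the same normalization of the weight. Then their
complexes $CY$ form an exact triangle of complexes of $\B$-modules. Let $D_0$ be
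the diagram with the crossing smoothed.

\begin{lemma}\label{skein}
If $CY(D_0)$ is integrable, so is $CY(D_*).$
\end{lemma}

\emph{Proof:} Denote the variables on the left and right edges of the smoothing by
$x_1$ and $x_2,$ so that $\tilde x=x_1-x_2.$ In the formulas below, $d$ includes
the terms of $d_y$ coming from the components that miss the crossing. The
identities for $e$ take place in a torsion-free algebra of operators, so they hold
for the divided powers as well.

\vspace{0.05in}

\emph{Case 1: both passages lie on one component of $D_*.$} Then the two edges lie
on distinct components $\gamma_1,\gamma_2$ of $D_0.$ Put the base points of these
components on the two edges, and list $\gamma_2$ first and $\gamma_1$ second.
Abbreviate $y_{\gamma_a}$ and $\xi_{\gamma_a}$ to $y_a$ and $\xi_a,$ and put
$\tilde y=y_1-y_2.$

Put the base point of $D_*$ at the upper left end of the box. Its passages come
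in the order $\theta,\ \gamma_2,\ -\theta,\ \gamma_1.$ Hence
$$\hat u(D_*)=\hat u(D_0)+\theta\xi_2 .$$
Consider the Koszul complex $CY(D_0)\otimes\Lambda(\theta,\theta'),$ with
differential and raising operator
$$ d_y+\tilde x\,\partial_\theta+\tilde y\,\partial_{\theta'},\hspace{0.4in}
   e+\theta\,\partial_{\theta'} .$$
It is integrable. Use $y_1$ and $\tilde y$ as coordinates. Conjugation by
$1+\theta'\xi_2$ adds $\tilde y\xi_2$ to the differential and $\theta\xi_2$ to the
raising operator. The differential becomes
$$ d+y_1(\xi_1+\xi_2)+\tilde x\,\partial_\theta+\tilde y\,\partial_{\theta'} .$$
Now the elements that do not involve $\tilde y$ or $\theta'$ form a
$\B$-subcomplex, equal to $CY(D_*).$ Its inclusion is a quasi-isomorphism. The
number $(n-c-m)/2$ is the same for $D_0$ and $D_*,$ so the weights agree.

\vspace{0.05in}

\emph{Case 2: the passages lie on two components of $D_*.$} Outside the box, one
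component is an arc from the lower right end to the upper left end. The other is
an arc from the lower left end to the upper right end. Let $\xi_1$ and $\xi_2$ be
the sums of the $\xi_p$ along these two arcs, and let $y_1,y_2$ be the variables
of their components. Then $[d,\xi_1]=-\tilde x.$

Put the two base points at the two left ends of the box. Both carry the variable
$x_1.$ List the passages in the following order: the second arc, $-\theta,$
$\theta,$ the first arc. Then $\theta$ drops out of (\ref{uhat}), and
$\hat u(D_*)=\hat u(D_0).$ In the coordinates $y_2$ and $\tilde y=y_1-y_2,$ the
raising operator is that of $D_0,$ and the differential is
$$ d+\tilde x\,\partial_\theta+y_2(\xi_1+\xi_2)+\tilde y(\theta+\xi_1).$$
Conjugation by $1+\xi_1\partial_\theta$ fixes the raising operator and turns the
differential into $d+y_2(\xi_1+\xi_2)+\tilde y\theta.$ So $CY(D_*)$ is
equivariantly quasi-isomorphic to $\theta\cdot CY(D_0).$ The element $\theta$ has
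weight $1,$ and $(n-c-m)/2$ is larger by $1$ for $D_0$ than for $D_*.$ Again the
weights agree. $\square$

\vspace{0.1in}

{\bf 5. Proof of Theorem~\ref{thm-one}.}

\vspace{0.1in}

We show that $CY(D)$ is integrable, by induction on the number of crossings. By
Lemma~\ref{skein} and the induction hypothesis, integrability is not affected by
changing a crossing. So we may assume that $D$ is positive. By
Lemmas~\ref{basepoints} and \ref{braidrel} it is not affected by cyclic
permutations or braid relations either.

By the theorem of Geck and Pfeiffer [GP], any element of $S_n$ can be brought to a
product of distinct simple reflections by a sequence of conjugations by simple
reflections that never increase the length. Also, any non-reduced word acquires a
square after some braid relations. So our moves bring $D$ to a word that either
contains a square $\sigma_l^2$ or contains each generator at most once.

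In the first case, change one crossing of the square and cancel the pair. The
number of crossings drops, and the induction hypothesis applies.

In the second case, the closure of $D$ is an unlink and $m=n-c.$ Positive Markov
moves hold over $\Z$ without a shift [Kr], [HM, Section 2.3]. So $H(D)$ is a free
$\Z[x_\gamma]$-module with generators in bidegree $(0,0).$ It lies entirely in
homological degree $0.$ Therefore $HY(D)$ is a free
$\Z[x_\gamma,y_\gamma]$-module on generators of the same bidegree. For $m>0$ the
operator $e^{(m)}$ lowers the homological degree, so it kills these generators.
Thus $HY(D)$ is the tensor product of $\Z[x_\gamma,y_\gamma]$ with a trivial
module. It is integrable, and the induction is complete.

Multiplication by $\Z[x_\gamma,y_\gamma]$ is $\B$-equivariant, hence
$G$-equivariant. The Koszul complex of all the $x_\gamma,y_\gamma$ on $CY(D)$ is
integrable, and its homology is $\widehat H(D).$ The Weyl element of $G$ reverses
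weights, which gives $\widehat H(D)\cong\widehat H(D)^\dagger.$

For a knot,
$\widehat H^{i,j,h}\cong\overline H^{i,j,h}\oplus\overline H^{i,j,h-1}.$ Finitely
generated abelian groups can be cancelled from direct sums, so the symmetry of
$\overline H$ follows by induction on $h.$

All operators and homotopies above were constructed on bimodules over $\Z.$ So the
proof is unchanged if the bimodules are tensored with a field before $\HH$ is
applied. $\square$

\vspace{0.1in}

{\bf 6. Maps to the full twist.}

\vspace{0.1in}

\emph{Proof of Proposition~\ref{prop-ideal}:} The homology of the full twist is
free over $\Z$ and lies in even homological degrees [HM]. It follows that, for
$\Bbbk=\Z$ or a field, $H(U_k\otimes\Bbbk)=H(U_k)\otimes\Bbbk$ is a free
$\Bbbk[y]$-module.

The splitting map $\psi$ changes $N_k$ crossings so as to make the braid trivial.
At each of them it is the map $C_+\to C_-$ equal to $1$ on $B_l$ and to
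$y_\gamma-y_{\gamma'}$ on $R.$ Together with Lemma~\ref{braidrel}, this gives a map
$H(U_k\otimes\Bbbk)\to\Bbbk[x,y].$ Its bidegree gives (\ref{degalpha}). It becomes
an isomorphism once the differences of the $y$'s are inverted. By freeness it is
injective for every $\Bbbk.$ Hence $J_k$ is a saturated subgroup of $\Z[x,y].$ In
characteristic zero the image of $\psi$ is the ideal generated by the alternating
polynomials [GH]. So $J_k$ contains all the integral ones.

An element of $SL_2(\Q)$ acts semilinearly on $J_k\otimes\Q.$ So its action
differs from the linear substitution by a module automorphism of this ideal. Such
an automorphism is a nonzero scalar. The scalars form a character of $SL_2(\Q),$
which must be trivial. $\square$

\vspace{0.1in}

In particular, the Weyl element sends $\Delta_\mu$ to $\pm\Delta_{\mu'}.$

The defining relations of the $B_l$ and the maps $b,b^*$ involve only differences
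of variables. Let $\overline U_k\subset U_k$ consist of the elements that can be
written using differences of $x$'s and differences of $y$'s. Then
$U_k=\overline U_k\otimes\Z[x_1,y_1]$ as a complex of $\B$-modules. So
$\overline U_k$ is quasi-isomorphic to the Koszul complex of $x_1,y_1$ on $U_k,$
and is integrable.

The homology of $\overline U_k$ is the part of $J_k$ invariant under simultaneous
translations of the $x$'s and of the $y$'s. By the scalar argument above,
translations act on $J_k\otimes\Q$ in the usual way. Hence $\Delta_\mu$ is
represented by a cycle of $\overline U_k.$

Let $V$ be the truncation of $\overline U_k$ which keeps the terms of
$\delta$-degree smaller than that of $\Delta_\mu,$ and the cycles of the same
degree. It is an integrable complex, free of finite rank over $\Z.$ Its homology
contains $\Delta_\mu$ and $\Delta_{\mu'}.$

The cycle $\Delta_\mu$ depends on $y,$ so it does not directly give a map of
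rigged complexes. We correct this by resolving $R.$ We regard $R$ as rigged for
the identity permutation, with $\xi_p=u=0.$

\begin{lemma}\label{eval}
There are a rigged complex $P,$ an equivalence $P\to R,$ and a map of rigged
complexes $\mathrm{ev}:V\otimes P\to M_k.$ Here $\hat u$ acts on $V\otimes P$ as
$e\otimes1+1\otimes\hat u.$ For any cycle $v\in V,$ the map
$\mathrm{ev}(v\otimes-)$ is homotopic to $P\to R$ followed by $v|_{y=0}.$
\end{lemma}

\emph{Proof:} Let $Y$ be the polynomial ring on the differences of the $y$'s, and
let $Y^*$ be its graded dual. Let $\Lambda$ be the exterior algebra on
$\xi_1,\dots,\xi_k$ modulo their sum. On $\widetilde P=R\otimes\Lambda\otimes Y^*$
let $\xi_l$ act by multiplication, and put
$$ d=-\Big(\sum_l\xi_ly_l\Big)^{\!\top},\hspace{0.3in}
   \hat u=-\Big(\sum_lx_l\frac{\partial}{\partial y_l}\Big)^{\!\top},$$
where the transpose is taken in the factor $Y.$ Then $[d,\xi_l]=0$ and
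$[d,\hat u]=\sum x_l\xi_l,$ and $\hat u$ has integral divided powers. So
$\widetilde P$ satisfies the conditions for a rigging, except that it is not
bounded below. It is a Koszul resolution of $R,$ and the projection
$\widetilde P\to R$ respects all the operators.

An element $\phi\in Y^*$ takes $v\in V$ to an element
$\phi(v)\in\Hom(R,M_k)\subset M_k.$ Put
$$\mathrm{ev}(v\otimes a\lambda\phi)=(-1)^{|v||\lambda|}\,a\lambda\,\phi(v),
\hspace{0.3in} a\in R,\ \lambda\in\Lambda .$$
This map commutes with the $\xi_l.$ It commutes with $d$ and $\hat u$ because of
the identities
\begin{eqnarray*}
d\,\phi(v)&=&\phi(d_yv)-\phi\Big(\sum\xi_ly_lv\Big),\\
\hat u\,\phi(v)&=&\phi(ev)-\phi\Big(\sum x_l\,\partial v/\partial y_l\Big).
\end{eqnarray*}
Let $P$ be a truncation of $\widetilde P$ as in the proof of
Lemma~\ref{braidrel}. Since $V$ and $M_k$ are bounded, $\mathrm{ev}$ factors
through $V\otimes P$ if the truncation is deep enough. The inclusion of the degree
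zero term $R\subset P$ is a homotopy inverse to $P\to R.$ On this term
$\mathrm{ev}(v\otimes-)$ is $v|_{y=0}.$ $\square$

\vspace{0.1in}

{\bf 7. Cones in a family over the projective line.}

\vspace{0.1in}

We prove Theorem~\ref{thm-two}. List all the factors $\Cone(\alpha_{\mu_a})$ of
the inserted complexes, for $1\le a\le t.$ The corresponding list for
$\mathbf T'$ consists of the $\Cone(\alpha_{\mu'_a}).$ For each $a$ choose $V_a$
and $P_a$ as in Lemma~\ref{eval}.

For $S\subset\{1,\dots,t\},$ take the cabled diagram and put in the $a$-th place
the full twist if $a\in S,$ and $P_a$ if $a\notin S.$ Let $C_S$ be the Koszul
complex of all the $x_\gamma,y_\gamma$ on the complex $CY$ of this diagram. Since
$P_a\to R$ is an equivalence, $C_S$ is integrable by Theorem~\ref{thm-one}.

A box containing $V_a\otimes P_a$ gives the tensor product of $V_a$ with the
complex for the box $P_a,$ as a complex of $\B$-modules. So Lemma~\ref{eval}
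gives $\B$-equivariant chain maps
\begin{equation}\label{cube}
V_a\otimes C_S\lra C_{S\cup\{a\}},\hspace{0.3in}a\notin S.
\end{equation}
The maps for distinct $a$ act on distinct boxes. Hence they commute, with the
usual signs.

Suppose we choose a cycle $v_a\in V_a$ representing $\Delta_{\mu_a}$ for each $a.$
Then (\ref{cube}) turns the $C_S$ into a cube. The Koszul complex of the
$y_\gamma$ just sets them to zero. So, by the last statement of
Lemma~\ref{eval}, the total complex of the cube has homology
$\widehat H(D,\mathbf T).$ In the same way, cycles representing
$\pm\Delta_{\mu'_a}$ give $\widehat H(D,\mathbf T').$

We now join these two cubes by a family. All sheaves and maps below are
equivariant for the diagonal torus. The complex $\L(V_a)$ has constant homology
sheaves, which have no higher cohomology. So its hypercohomology is $H(V_a).$ The
class $\Delta_{\mu_a}$ therefore defines a morphism in the derived category from
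a shift of $\O$ to $\L(V_a).$ Its value at $0$ is $\Delta_{\mu_a}.$ Its value at
$\infty$ is the image of $\Delta_{\mu_a}$ under the inverse of the Weyl element,
that is, $\pm\Delta_{\mu'_a}.$ Represent this morphism by a chain map
$\O_a\to\L(V_a),$ where $\O_a$ is a bounded complex of vector bundles
quasi-isomorphic to that shift of $\O.$

Apply $\L$ to (\ref{cube}) and compose with these chain maps. We get a cube of
complexes of sheaves with vertices
$$\L(C_S)\otimes\bigotimes_{a\notin S}\O_a .$$
Let $\mathcal C$ be its total complex. Each vertex has constant homology sheaves.
By Lemma~\ref{borel}, so does $\mathcal C.$ Write its homology as $A\otimes\O,$
where $A$ is a triply-graded abelian group.

A local coordinate at $0$ acts injectively on the terms of $\mathcal C$ and on
its homology sheaves. Hence the fiber of $\mathcal C$ at $0$ has homology $A.$
The same is true at $\infty.$

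The fiber of $\O_a$ at either point is a complex of free abelian groups with
homology $\Z.$ So we may replace it by the span of one cycle. The fiber of
$\mathcal C$ at $0$ then becomes the cube for $\mathbf T.$ The fiber at $\infty$
becomes the cube for $\mathbf T',$ with its weights reversed and with $\delta$ and
$h$ unchanged. Thus
$$\widehat H(D,\mathbf T)\cong A\cong\widehat H(D,\mathbf T')^\dagger.
\hspace{0.3in}\square$$

\vspace{0.1in}

{\bf 8. Rows and columns.}

\vspace{0.1in}

From now on the coefficients are rational. A complex on $r-1$ strands is placed on
the last $r-1$ of $r$ strands, so that $x_1$ belongs to the new strand. We use the
following properties of the complexes $K_r$ ([Ho], [HM, Section 2.4]), restated in
our normalization.

\begin{itemize}
\item[(i)] $K_1$ is the Koszul complex of the variable on its strand. Tensoring
$K_r$ with any $B_l,$ on either side, gives a contractible complex.
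\item[(ii)] On $r$ strands, the homology of $\Hom(R,K_r)$ is one-dimensional and
lies in bidegree $(0,0).$
\item[(iii)] $K_r$ is homotopy equivalent to the cone of a map
$\iota:K_{r-1}\to K_{r-1}\otimes M_r$ of bidegree $(r,\,2-2r).$
\end{itemize}

By (iii) and induction, we may assume that $K_r$ lies in degrees $\le0$ and that
its term of degree $0$ is $R.$ The bimodules $B_l$ are self-adjoint up to a shift.
So by (i), only the copies of $R$ in the source contribute to the homology of the
complexes $\Hom(K_{r-1},K_r)$ and $\Hom(K_r,K_r).$ By (ii), neither complex has
homology in negative homological degrees. Moreover, the endomorphisms of $K_r$ of
homological degree $0$ are scalars, up to homotopy. In particular, each $x_l$ is
null-homotopic on $K_r.$

\begin{lemma}\label{row}
If $T$ has one row and $r$ boxes, then $K_1\otimes K_T\simeq K_r.$
\end{lemma}

\emph{Proof:} Let $\mu=(r-1,1).$ By induction, it suffices to show that the map
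$$1\otimes\alpha_\mu:K_{r-1}\lra K_{r-1}\otimes M_r$$
is a nonzero multiple of $\iota.$ By (\ref{degalpha}) the two maps have the same
bidegree. The composition of $1\otimes\alpha_\mu$ with the map to $K_r$ has
negative homological degree, so it vanishes. Hence $1\otimes\alpha_\mu$ is the
composition of $\iota$ with an endomorphism of $K_{r-1}$ of bidegree $(0,0).$ That
endomorphism is a scalar.

To see that the scalar is not zero, we restore the variables $y.$ As in [GH], a
pure braid gives a complex over $\Q[y_1,\dots,y_r]$ whose differential squares to
$\sum y_l(x_l-x_l').$ A cycle of $U_k$ is a morphism between two such complexes,
and so is $\psi.$ By the induction hypothesis, the product of $K_1$ with the cones
of the cycles $\Delta_{(k-1,1)}$ for $k<r$ is such a complex $X,$ and it reduces
to $K_{r-1}$ at $y=0.$

By (ii), the homology of $\Hom(R,X)$ is a free $\Q[x_1,y]$-module on one generator
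$\varepsilon.$ The variables $x_2,\dots,x_r$ kill $\varepsilon,$ because on $r-1$
strands there is no homology in bidegree $(1,0).$

By (ii) and (iii), the homology of $\Hom(R,K_{r-1}\otimes M_r)$ lies in the
homological degrees $2-2r$ and $0.$ These are even. So the homology $W$ of
$\Hom(R,X\otimes M_r)$ is free over $\Q[y],$ and setting $y=0$ is injective on $W$
in degree $2-2r.$

Let $w\in W$ be the image of $\varepsilon$ under the cycle $\Delta_\mu.$ It has
degree $2-2r.$ The splitting map sends it to a nonzero multiple of
$$\Delta_\mu\,\varepsilon=\pm x_1\prod_{2\le l<l'}(y_l-y_{l'})\,\varepsilon\ne0.$$
So $w\neq0,$ and $w$ stays nonzero at $y=0.$ Therefore $1\otimes\alpha_\mu$ is not
null-homotopic. $\square$

\vspace{0.1in}

Let $E$ be the exterior algebra on $r-1$ generators of bidegree $(1,-1).$ The
factor $K_1$ is the Koszul complex of $x_r,$ and $x_1,\dots,x_{r-1}$ are
null-homotopic on $K_r.$ So for the one-row tableau $T$ we get
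\begin{equation}\label{rowhom}
\widehat H(D,T)\cong H(D,S^r)\otimes E,
\end{equation}
up to a shift.

For a complex of bimodules $X,$ let $\kappa_lX$ be the cone of $x_l-x'_l$ on $X.$

\begin{lemma}\label{column}
If $T'$ has one column and $r$ boxes, then
$K_{T'}\simeq\kappa_1\cdots\kappa_{r-1}B^{(r)},$ up to a shift.
\end{lemma}

\emph{Proof:} Put $B=B^{(r)},$ $B'=B^{(r-1)}$ and $\mu=(2,1^{r-2}).$ Each
$x_l-x'_l$ is null-homotopic on $\Cone(\alpha_\mu).$ Indeed, Lemma~\ref{eval}
presents this complex as the cone of a map $P\to M_r$ that commutes with $\xi_l.$
So by induction
$$K_{T'}\simeq\kappa_2\cdots\kappa_{r-1}\big(B'\otimes\Cone(\alpha_\mu)\big).$$

We use the minimal complex of the full twist on two strands colored $1$ and
$r-1$ [HRW]. In our normalization it reads
$$ B'\otimes M_r\simeq\Big(B\{s+1\}\xrightarrow{x_1-x'_1}B\{s\}\lra B'\{s\}\Big),
\hspace{0.3in}s=r(r-2).$$
The second arrow is the quotient map, and the last term has homological degree
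$2-2N_r.$ By (\ref{degalpha}), $\alpha_\mu$ has bidegree $(s,\,2-2N_r).$ The
endomorphisms of $B'$ of weight zero are scalars. So
$1\otimes\alpha_\mu:B'\to B'\otimes M_r$ is a multiple of the inclusion of the last
term. If the multiple is nonzero, the cone is $\kappa_1B,$ and the lemma follows.

Suppose that the multiple is zero. We compute the part with $h=0$ of
$\widehat H(D,T')$ for the one-strand diagram $D.$ The modules $\Hom(R,B)$ and
$\Hom(R,B')$ are free of rank one over $R,$ with generators of weights $N_r$ and
$N_{r-1}.$ So both differentials in $\Hom(R,B'\otimes M_r)$ vanish at $x=0.$ Hence
$B'\otimes\Cone(\alpha_\mu)$ contributes dimension $1+3,$ and each $\kappa_l$
doubles it. The total is $2^r.$ But by Theorem~\ref{thm-two}, (\ref{rowhom}) and
(ii), this dimension is $2^{r-1}.$ This is a contradiction. $\square$

\vspace{0.1in}

We can now prove Theorem~\ref{thm-three}. Let $X$ be any complex inserted into the
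cable $D^r.$ The $l$-th strand of the cable runs from the bottom of $X$ to its top.
The sum of the $\xi_p$ along this strand is a homotopy between $x'_l$ and $x_l$ on
$\HH(X\otimes M(D^r)).$ This homotopy is linear over $\Q[x_1,\dots,x_r].$ So after
the closure each cone $\kappa_l$ splits, compatibly with the Koszul complex of the
$x$'s. By Lemma~\ref{column},
$$\widehat H(D,T')\cong H(D,\Lambda^r)\otimes E,$$
up to a shift.

The mirror $E^\dagger$ has generators of bidegree $(-1,1),$ so it is a shift of
$E.$ Theorem~\ref{thm-two} and (\ref{rowhom}) now give
$$H(D,S^r)\otimes E\cong H(D,\Lambda^r)^\dagger\otimes E,$$
up to a shift. All these spaces are finite-dimensional. Dividing their Poincar\'e
polynomials by that of $E$ proves the theorem. $\square$

\vspace{0.2in}

{\bf References}

\noindent
[Co] L.~Conners, Row-column mirror symmetry for colored torus knot homology,
Selecta Math. 30 (2024).

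\noindent
[CPSK] E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, Rational and generic
cohomology, Invent. Math. 39 (1977), 143--163.

\noindent
[DGR] N.~Dunfield, S.~Gukov and J.~Rasmussen, The superpolynomial for knot
homologies, Experiment. Math. 15 (2006), 129--159.

\noindent
[EH] B.~Elias and M.~Hogancamp, Categorical diagonalization of full twists,
arXiv:1801.00191.

\noindent
[GGS] E.~Gorsky, S.~Gukov and M.~Sto\v{s}i\'c, Quadruply-graded colored homology
of knots, arXiv:1304.3481.

\noindent
[GH] E.~Gorsky and M.~Hogancamp, Hilbert schemes and $y$-ification of
Khovanov--Rozansky homology, Geom. Topol. 26 (2022), 587--678.

\noindent
[GHM] E.~Gorsky, M.~Hogancamp and A.~Mellit, Tautological classes and symmetry in
Khovanov--Rozansky homology, arXiv:2103.01212.

\noindent
[GL] P.~Galashin and T.~Lam, Positroids, knots, and $q,t$-Catalan numbers, Duke
Math. J. 173 (2024).

\noindent
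[GP] M.~Geck and G.~Pfeiffer, On the irreducible characters of Hecke algebras,
Adv. Math. 102 (1993), 79--94.

\noindent
[GS] S.~Gukov and M.~Sto\v{s}i\'c, Homological algebra of knots and BPS states,
arXiv:1112.0030.

\noindent
[HM] M.~Hogancamp and A.~Mellit, Torus link homology, arXiv:1909.00418.

\noindent
[Ho] M.~Hogancamp, Categorified Young symmetrizers and stable homology of torus
links, Geom. Topol. 22 (2018).

\noindent
[HRW] M.~Hogancamp, D.~Rose and P.~Wedrich, A skein relation for singular Soergel
bimodules, arXiv:2107.08117.

\noindent
[Kh] M.~Khovanov, Triply-graded link homology and Hochschild homology of Soergel
bimodules, Internat. J. Math. 18 (2007).

\noindent
[KR] M.~Khovanov and L.~Rozansky, Matrix factorizations and link homology II,
Geom. Topol. 12 (2008), arXiv:math/0505056.

\noindent
[Kr] D.~Krasner, Integral HOMFLY-PT and $sl(n)$-link homology, Int. J. Math. Math.
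Sci. (2010).

\noindent
[LMRSW] Y.~L.~Liu, A.~Mazel-Gee, D.~Reutter, C.~Stroppel and P.~Wedrich, A braided
monoidal $(\infty,2)$-category of Soergel bimodules, arXiv:2401.02956.

\noindent
[MSV] M.~Mackaay, M.~Sto\v{s}i\'c and P.~Vaz, The 1,2-coloured HOMFLY-PT link
homology, Trans. Amer. Math. Soc. 363 (2011).

\noindent
[OR] A.~Oblomkov and L.~Rozansky, Dualizable link homology, arXiv:1905.06511, and
Soergel bimodules and matrix factorizations, arXiv:2010.14546.

\noindent
[We] P.~Wedrich, Exponential growth of colored HOMFLY-PT homology, Adv. Math. 353
(2019).

\noindent
[WW] B.~Webster and G.~Williamson, A geometric construction of colored HOMFLYPT
homology, Geom. Topol. 21 (2017), arXiv:0905.0486.

\noindent
[Xu] Y.~Xu, Colored HOMFLY homology for positive two-strand torus knots,
arXiv:2611.35424.

\end{document}
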